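# Locally free subgroups of hyperbolic groups

Claude

*Autonomous unpublished manuscript*

A group is called locally free when all its finitely generated subgroups are free. Such a group need not be free, but it is free if it lies in a free product of free groups and surface groups. We show that, among cubulated hyperbolic groups, essentially only these free products force this conclusion.

**Theorem.** *Let $G$ be a word-hyperbolic group acting properly and cocompactly on a CAT(0) cube complex. Every locally free subgroup of $G$ is free if and only if $G$ is virtually a free product of surface groups and a free group.*

On the way we prove Anderson's conjecture [2, Conjecture 1.1] that the fundamental group of every finite-volume hyperbolic 3-manifold contains a non-free, locally free subgroup (Proposition 3). Maskit [25] found a Kleinian example of such a subgroup. Anderson [2] found them in infinitely many commensurability classes of finite-volume manifolds, and Kent [18] in fibred ones. Leary, Niblo and Wise [20], prompted by a question of Anderson, found them in certain hyperbolic free-by-cyclic groups. The closest general result is Wilton's theorem [31] that a cubulated hyperbolic group is free, is a surface group, or has a one-ended quasiconvex subgroup of infinite index. The idea of deleting a sparse family of walls comes from his work [29, 31].

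In this note a *surface group* is the fundamental group of a closed surface of negative Euler characteristic, and $\mathcal F$ is the class of finitely generated free products of surface groups and a free group. A *cubulated* group is a torsion-free group satisfying the hypothesis of the Theorem. It is virtually compact special [1], and its quasiconvex subgroups are separable and cubulated [13]. A *factor* of a group is a conjugate of a one-ended factor of its Grushko decomposition. An *elevation* to $H$ of a cyclic subgroup $C$ is a non-trivial intersection $H\cap gCg^{-1}$, and elevations are distinct if they come from different double cosets $HgC$. Immersions of graphs of groups are injective on fundamental groups [3].

By Kurosh's subgroup theorem, a locally free subgroup of a group in $\mathcal F$ is free. Since torsion-free virtually free groups are free, this proves the easy half of the Theorem. For the other half we begin with a variant of the group of Kurosh that Maskit used.

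**Proposition 1.** *Let $S_0,S_1,\dots$ be compact connected surfaces with non-empty boundary and negative Euler characteristic. For each $n$, identify the boundary curves of $S_{n+1}$ with disjoint two-sided curves in the interior of $S_n$ whose union does not separate $S_n$. The fundamental group $K$ of the resulting space is locally free and not free.*

**Proof.** The surface $S_0$ deformation retracts to a graph containing the attaching curves as disjoint circles. Hence $S_0\cup\dots\cup S_n$ is homotopy equivalent to $S_1\cup\dots\cup S_n$ with arcs attached. By induction its fundamental group $K_n$ is free, and $K$ is the strictly ascending union of the $K_n$.

If $K$ were free, $K_0$ would lie in a finitely generated free factor $F$. Let $K$ act on a tree with trivial edge stabilizers and with $F$ as a vertex stabilizer. If $K_n$ is elliptic, so are the boundary curves of $S_{n+1}$, and therefore so is $\pi_1S_{n+1}$. A non-trivial element fixes at most one vertex, so $K_{n+1}$ is elliptic. Thus $K=F$, which is absurd. ∎

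**Proposition 2.** *Let $G$ be a hyperbolic group or the fundamental group of a finite-volume hyperbolic 3-manifold. Suppose that $G$ contains two non-commensurable convex cocompact surface subgroups that intersect non-trivially. Then $G$ contains a non-free, locally free subgroup.*

**Proof.** We may take both surfaces to be orientable. Their intersection $J$ is finitely generated and has infinite index in each. By Scott's theorem [26] we may pass to finite covers, still containing $J$, in which all short elements lie in $J$. We may also arrange that $J$ is carried by a subsurface of the second whose complement has a component $\Theta$ of negative Euler characteristic. The combination theorem [10, 24] says that the two groups then generate their amalgam over $J$. So $G$ contains the fundamental group of a space obtained by attaching $\Theta$ to a closed surface $\Sigma$ along essential loops.

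Replace $\Theta$ by a finite cover with boundary curves $c_1,\dots,c_k$, where $k\ge2$. Using [26] and then abelian covers, choose for each $j$ a finite cover of $\Sigma$ in which $c_j$ has three disjoint simple lifts of degree one whose union does not separate. Cut along one of these lifts to obtain a surface $P_j$.

Take four copies $\Theta_1,\dots,\Theta_4$ of $\Theta$. For $j\geq2$, use copies of $P_j$ to join the curves $c_j$ of $\Theta_1$ and $\Theta_2$, and those of $\Theta_3$ and $\Theta_4$. Use a copy of $P_1$ to join the curves $c_1$ of $\Theta_2$ and $\Theta_3$. The result is a connected surface $S$ with two boundary curves, both copies of $c_1$.

Chain together copies of $S$ by attaching the boundary of each to the two uncut lifts of $c_1$ in the preceding copy of $P_1$. At every piece the curves used are distinct elevations, so this space is an immersed graph of groups over $\Sigma\cup\Theta$. Now apply Proposition 1. ∎

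**Proposition 3.** *The fundamental group of every finite-volume hyperbolic 3-manifold contains a non-free, locally free subgroup.*

**Proof.** Any two disjoint closed round discs in the sphere at infinity are separated by the limit circle of a quasi-Fuchsian closed surface subgroup. This is due to Kahn and Markovic [16] for closed manifolds and to Cooper and Futer [9] for cusped ones. Choose two such subgroups whose limit circles lie in thin neighbourhoods of perpendicular great circles. The circles are distinct and they meet. For convex cocompact subgroups, the intersection of the limit sets is the limit set of the intersection [27]. So Proposition 2 applies. ∎

Next we treat groups that split over $\mathbb Z$. A *pair* is a non-abelian free group of finite rank with a finite malnormal family of maximal cyclic subgroups. It is *indecomposable* if it has no relative free splitting. It is *rigid* if it also has no relative cyclic splitting and is not a thrice-punctured sphere. We use three theorems of Wilton.

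- **(W1)** A finitely generated group given by a minimal graph of groups with infinite cyclic edge groups is one-ended if and only if no vertex group splits freely relative to its edge groups [29, Theorem 18].
- **(W2)** The pair induced on a sufficiently deep finite-index normal subgroup of a rigid pair stays indecomposable when any one elevation is discarded [29, Theorem 8].
- **(W3)** Every indecomposable pair receives a $\pi_1$-injective map from a compact, possibly disconnected surface. The boundary curves of each component are distinct elevations, and all members of the family are covered with the same positive total degree [30].

Given an action on a tree, say that a subgroup *crosses* a cyclic group $C$ if its minimal subtree contains an edge whose stabilizer is commensurable with $C$. The next proof combines the constructions of [29] and [30].

**Proposition 4.** *Let $G$ be a one-ended hyperbolic group acting minimally on a tree $T$ with finitely generated free vertex stabilizers and infinite cyclic edge stabilizers. If $G$ is not a surface group, then some edge stabilizer is crossed by two non-commensurable surface subgroups.*

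**Proof.** First allow $G$ to be a surface group, and pass to the tree of cylinders of $T$. The quotient graph is bipartite, with cyclic vertices and indecomposable pairs. Since $G$ is subgroup separable [32], we may assume that each edge group equals the adjacent cyclic vertex group.

Choose a surface at each pair by (W3). Pass to the covers given by a deep normal subgroup of $G$ and take several copies. We can thus arrange that, at each cyclic vertex, all boundary curves have the same degree and all edges carry the same even number of them. Glue these curves in pairs, never pairing two from one edge. This gives immersed closed surfaces. So every edge of the tree of cylinders lies in the minimal subtree of a surface subgroup, and every edge stabilizer of $T$ is crossed by one.

Now suppose that $G$ is not a surface group. Let $T_J$ be its JSJ tree [7] in bipartite form, to which the above also applies. Its non-cyclic vertices are rigid or quadratically hanging, and no cyclic vertex of valence two joins two hanging vertices. After passing to finite index, edge groups equal the adjacent cyclic vertex groups and (W2) holds at each rigid vertex.

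Choose a non-cyclic vertex $u$, hanging if possible, and a surface subgroup $\Sigma$ whose minimal subtree in $T_J$ contains $u$. The elements of $\Sigma$ that are elliptic in $T_J$ generate a non-trivial normal subgroup of $\Sigma$. Hence finitely many of them generate a group $D$ that is not elliptic in $T$. After conjugating in $\Sigma$, each generator of $D$ fixes a vertex of a finite subtree $B\subset T_J$ at distance greater than two from $u$.

Take a finite cover of the graph $G\backslash T_J$ with girth large compared with the diameter of $B\cup\{u\}$. Delete the image of $u$ and the adjacent cyclic vertices of valence two. Every remaining cyclic vertex has valence at least two. A non-cyclic vertex loses at most one edge, and only if it is rigid. By (W1) and (W2), the component containing the image of $B$ has one-ended fundamental group $G_0$.

Since $D\le\Sigma\cap G_0$, the minimal subtrees of $\Sigma$ and $G_0$ in $T$ share an edge. By the first part of the proof, its stabilizer is crossed by a surface subgroup of $G_0$. This subgroup is not commensurable with $\Sigma$, because its minimal subtree in $T_J$ misses $u$. ∎

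Closed surfaces inside the vertex groups need a further argument. We kill them, apply Proposition 4, and lift the result.

**Proposition 5.** *Let $G$ be a one-ended cubulated group that splits as a finite graph of groups with vertex groups in $\mathcal F$ and infinite cyclic edge groups. If $G$ is not a surface group, it contains a non-free, locally free subgroup.*

**Proof.** The group $G$ is locally quasiconvex [6]. By Proposition 2 it suffices to find two non-commensurable surface subgroups that intersect non-trivially.

A *model* for a subgroup is a connected space with that fundamental group, built as follows. Start with a finite graph $\Gamma$, possibly disconnected. Replace some vertices, called *thick*, by closed surfaces. Then attach annuli along reduced loops. We require every edge to be traversed by a loop.

Each vertex $v$ of the Bass–Serre forest of $\Gamma$ has a Whitehead graph $W_v$. Its vertices are the edges at $v$, and it has one edge, called a *corner*, for each passage through $v$ of the axis of a loop. A lift of a loop lying in a thick vertex counts as a corner that forms a component by itself. Let $\mu$ be the number of orbits of corners at thick vertices.

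Consider all models of one-ended subgroups that are not surface groups. Choose one that minimizes $\mu$, then minimizes the total length of the loops, and then maximizes the number of cells of $\Gamma$. Replace $G$ by this subgroup. If $\mu=0$, Proposition 4 applies, so assume that $\mu>0$.

We claim that the $W_v$ may be taken to be connected and without cut vertices or leaves. Let $v$ be thick, with group $\Sigma$. Then $G$ splits with $\Sigma$ as a central vertex group and with one edge for each orbit of components of $W_v$. The edge group is the stabilizer $\Sigma_0$ of the component. As $G$ is one-ended, the edge groups are non-trivial and the outer vertex groups do not split freely relative to them.

Take one outer vertex group and *cap* each of its edge groups, by attaching a separate finite-index subgroup of $\Sigma$. Use $\Sigma_0$ itself if it has finite index, and otherwise a cover in which $\Sigma_0$ is carried by a subsurface [26]. The result is a one-ended subgroup of $G$. For some outer vertex it is not a surface group, since otherwise $G=\Sigma$. A cap of the second kind can be cut into graphs and annuli, so it contributes nothing to $\mu$. Our choice of model therefore forces a single orbit of components, with stabilizer of finite index. After replacing $\Sigma$ by this stabilizer, $W_v$ is connected.

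At the other vertices $W_v$ is connected by one-endedness. If some $W_v$ had a cut vertex, a finite subgraph would hang from a cut vertex; for thick $v$ this is because $\Sigma$ is one-ended. Unfolding the corresponding edge would move that subgraph to a new vertex, lowering $\mu$ or adding a cell. An edge traversed only once could be collapsed, shortening the loops. This proves the claim.

Pass to a finite-index normal subgroup $G'$ in which every non-trivial element of a thick vertex group moves every vertex of $W_v$ a large distance, in particular more than $\mu$. Collapse the thick vertices of the covering model to points, obtaining a quotient $\bar G$ of $G'$. The loops remain reduced, and two axes that coincide in the quotient have lifts that coincide. So $\bar G$ is an acylindrical graph of free groups with cyclic edge groups, and is hyperbolic [4].

The new Whitehead graphs are still connected and have no cut vertices, so $\bar G$ is one-ended by Whitehead's lemma and (W1). It is not a surface group. Otherwise spines of subsurfaces would fold onto the components of the graph. A last fold would create a cut vertex, so there would be no folds and every Whitehead graph would be a circle. But those coming from thick vertices are not circles.

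By Proposition 4, some edge group of $\bar G$ is crossed by two non-commensurable surface subgroups. It now suffices to lift an arbitrary surface subgroup $\bar\Sigma\le\bar G$ to $G'$ so that its edge groups lift into edge groups. Suitable conjugates of the two lifts will then intersect.

The induced splitting of $\bar\Sigma$ cuts the surface into pieces. Each piece $Z$ maps $\pi_1$-injectively to the graph, and its boundary curves are distinct elevations of loops. After a homotopy, the preimages of the midpoints of edges are arcs cutting $Z$ into polygons whose other sides are corners. The corners of a polygon trace a closed path in the quotient of some $W_v$. If this path does not lift to a closed path, puncture the polygon. A punctured polygon has more than $\mu$ corners.

The punctured surface maps to the model of $G'$. The image $V$ of its fundamental group is a free product of a free group and of subgroups $V_u$ of thick vertex groups. Since $Z$ is $\pi_1$-injective in $\bar G$, killing the punctures and killing the $V_u$ both reduce $V$ to $\pi_1Z$. Hence $H_1(V_u)$ is generated by the punctures at $u$.

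Suppose that $V_u$ had finite index $n$ in a thick vertex group of $G$. Then there would be more than $n$ punctures at $u$, and so more than $n\mu$ corners. But the corners of $Z$ at $u$ lie in distinct $V_u$-orbits, and there are at most $n\mu$ such orbits. So every $V_u$ has infinite index.

Take the Grushko decomposition of $V$ relative to the boundary curves and the $V_u$. As $\pi_1Z$ does not split freely relative to its boundary, a single free factor $V^*$ maps onto $\pi_1Z$ and contains conjugates of all the boundary curves. Glue the groups $V^*$ in the pattern of the pieces. This is an immersion, because its projection to $\bar G$ is one.

If some $V^*$ contains a conjugate of a non-trivial $V_u$, cap all such subgroups, using covers deep enough to keep an immersion. By (W1) the result is one-ended. It contains a cap with infinite index, so it is not a surface group, and it has a model with $\mu=0$. This contradicts our choice. So each $V^*$ maps isomorphically to $\pi_1Z$, and we have the required lift. ∎

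Call a torsion-free hyperbolic group *rigid* if it is one-ended and does not split over $\mathbb Z$. Its boundary is then a Peano continuum without local cut points [7]. Mackay [23] showed that there is a constant $L\ge1$ such that any two points at distance $r$ from a point $p$ are joined by an arc whose distance from $p$ stays between $r/L$ and $2Lr$.

Let a hyperbolic group $G$ act minimally on a tree $T$ with quasiconvex edge stabilizers. Choose a graph on which $G$ acts geometrically, with an equivariant simplicial map onto $T$. The *wall* of an edge is the preimage of its midpoint. Preimages of subtrees are uniformly quasiconvex. If $G$ is cubulated, separability of the edge stabilizers gives, for each $R$, a finite-index normal subgroup whose translates of any one wall are more than $R$ apart. We call such a subgroup *$R$-deep*.

**Proposition 6.** *Suppose that $G$, acting on $T$ as above, is rigid. There is an $R$ with the following property. Let $H\le G$ act cocompactly on a subtree $T'$, with $H_v$ of finite index in $G_v$ for each vertex $v$ of $T'$. Suppose that the walls of the edges leaving $T'$ are more than $R$ apart. If a subtree $T''\subset T'$ is at distance more than $R$ from those edges, then the groups $H_v$, for $v\in T''$, lie in a single factor of $H$.*

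**Proof.** The subgroup $H$ is quasiconvex. Fix a base point $o$ above $T''$ and use a visual metric with parameter $\epsilon$. Write $C$ for constants that do not depend on $R$, $H$ or $o$.

List the leaving edges $e_1,e_2,\dots$ so that the distances $\rho_j$ from $o$ to their walls are non-decreasing. Let $w_j$ be a nearest point of the $j$th wall. Let $U_j$ be the open set of boundary points that lie beyond $e_j$ and are not limit points of its wall. Then $\partial H=\partial G\setminus\bigcup U_j$. Every ray from $o$ to $U_j$ passes within $C$ of $w_j$, so $U_j$ lies in a ball $B(p_j,r_j)$ with $p_j\in\overline{U_j}$ and $r_j=Ce^{-\epsilon\rho_j}$.

Let $x$ and $y$ be limit points of vertex groups of $T''$. The rays from $o$ to $x$ and $y$ stay at distance at least $R-C$ from $w_j$. For $i<j$, a ray from $o$ to $U_i$ is within $C$ of the half-space beyond $e_i$ after time $\rho_i$. At time $\rho_j$ it is therefore at least $R-C$ from $w_j$. So, for large $R$, the ball $B(p_j,5L^2r_j)$ misses $x$, $y$ and every $U_i$ with $i<j$.

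Take a path from $x$ to $y$ missing $U_1,\dots,U_{j-1}$. If it meets $U_j$, consider its first and last visits to the sphere of radius $2Lr_j$ about $p_j$. Replace the part between them by an arc whose distance from $p_j$ is between $2r_j$ and $4L^2r_j$. The new path misses $U_1,\dots,U_j$.

A nested intersection of continua is a continuum, so $x$ and $y$ lie in one component of $\partial H$. This component is not a point, so its stabilizer is a factor of $H$. It is preserved by each $H_v$ with $v\in T''$. ∎

Let $\mathcal K$ be the class of cubulated groups all of whose locally free subgroups are free. It is closed under taking quasiconvex subgroups. We must show that $\mathcal K\subset\mathcal F$.

**Proposition 7.** *Let $G\in\mathcal K\setminus\mathcal F$, and let $g_1,\dots,g_s$ be non-trivial elements, where $s\ge0$. Then $G$ has a rigid quasiconvex subgroup containing no conjugate of a non-trivial power of any $g_i$.*

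**Proof.** Some factor of $G$ is not a surface group. If it is not rigid, then by Proposition 5 one of its JSJ vertex groups is not in $\mathcal F$, and we repeat. This process stops, by the strong accessibility theorem of Louder and Touikan [22]. That settles the case $s=0$.

Call an action on a tree *graded* by $\psi\colon G\to\mathbb Z$ if the vertices have integer heights, adjacent heights differ by one, and each $g$ raises heights by $\psi(g)$. Suppose first that $G$ is rigid and has a graded action on $T$, with quasiconvex edge stabilizers and with every $\psi(g_i)\ne0$.

Take $R$ from Proposition 6 and an $R$-deep subgroup $G'$. The axes of the conjugates of the $g_i$ fall into finitely many orbits under $G'\cap\ker\psi$, and each axis attains every height. For large $\rho$, choose one edge on a representative of each orbit, at heights $\rho,2\rho,3\rho,\dots$ respectively. Delete the orbits of these edges under $G'\cap\psi^{-1}(M\mathbb Z)$, where $M$ is much larger than all these heights. Let $H_\rho$ be the stabilizer, in this group, of the component containing a fixed vertex of height zero. No axis survives, so $H_\rho$ contains no conjugate of a non-trivial power of any $g_i$.

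By Proposition 6, a factor $\Sigma_\rho$ of $H_\rho$ contains $G'_v$ for all $v$ in a ball whose radius tends to infinity with $\rho$. If all the $\Sigma_\rho$ were surface groups, they would be commensurable by Proposition 2. Their common limit circle would contain the limit set of every vertex group, and so would be all of $\partial G$. This is impossible for a rigid group. So some $H_\rho$ is not in $\mathcal F$, and the case $s=0$ applies to it.

In general, take a special finite cover. A power of $g_i$ has a compact convex core, which contains a hyperplane having non-zero algebraic intersection with it. The core embeds in its canonical completion, and distinct hyperplanes of the core remain distinct there [14]. The tree dual to the extended hyperplane is graded by a class that is non-zero on this power.

Pass to a normal subgroup of finite index lying in all these covers. The conjugates of suitable powers of the $g_i$ fall into finitely many conjugacy classes in it, each with such a graded tree. Eliminate these classes one at a time by the argument above, passing to a rigid quasiconvex subgroup each time. Quasiconvexity ensures that each stage involves only finitely many conjugacy classes of maximal cyclic subgroups. ∎

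In the next proposition the free kernel may have infinite rank. Like the examples of [20], the subgroup that we construct comes from a second way of running through a free-by-cyclic group.

**Proposition 8.** *A virtually free-by-cyclic group in $\mathcal K$ lies in $\mathcal F$.*

**Proof.** Suppose that $G=N\rtimes\langle t\rangle$ is a counterexample, with $N$ free. Call a non-trivial finitely generated subgroup of $N$ *periodic* if it is normalized by an element outside $N$. We first arrange that $G$ is rigid and has no periodic subgroup.

If there is none, use Proposition 7 with $s=0$. Otherwise choose a periodic subgroup $B$ of least rank. The monodromy of the corresponding group $B\rtimes\mathbb Z$ is atoroidal and fully irreducible. So this group is cubulated [8, 12], it is not in $\mathcal F$, and its periodic subgroups have finite index in $B$ [5, Proposition 2.4]. Proposition 7 gives a rigid subgroup of infinite index, and this has no periodic subgroup.

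By a theorem of Linton [21], $N$ is the free product of a finitely generated group $A$ and the conjugates $C_i=t^iCt^{-i}$, $i\in\mathbb Z$, of a finitely generated group $C$. Choose $l$ so that $E=A*C_{-l}*\dots*C_l$ contains $t^{\pm1}At^{\mp1}$. Then
$$V=E*C_{l+1}=tEt^{-1}*C_{-l},$$
and $G$ is the HNN extension of $V$ over $E$. Its Bass–Serre tree $T$ is graded. At each vertex, the stabilizers of the upward edges are the conjugates of a free factor, and likewise for the downward edges.

This action is acylindrical. Free factors are malnormal, so a path with non-trivial stabilizer is monotone. The non-trivial stabilizers of upward paths of length $j$ from a vertex form a free factor system, which decreases with $j$ and is eventually constant. If it is never empty, the stabilizers of the tails of some ray form an increasing chain of non-trivial free factors of bounded rank. This chain stabilizes, and only finitely many orbits occur, so its limit is a periodic subgroup. This was excluded. It follows that $E$ is quasiconvex [17] and has infinite index in $V$.

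Take $R$ from Proposition 6 and an $R$-deep subgroup $G'$, and let $\Lambda=(G'\cap N)\backslash T$. This graph has the same finite number $m$ of edges between any two consecutive heights. Every vertex group is a copy of $V'=G'\cap V$. Call its half-edges *up-slots* and *down-slots*. Since $G'$ is normal, any up-slot can be joined to any down-slot. Every connected graph made in this way from copies of $V'$, with some slots possibly unused, defines a subgroup of $G$.

Increasing $R$ if necessary, every vertex of $\Lambda$ has at least two up-slots. Since $\Lambda$ is two-ended and edge-transitive, every edge then lies on a cycle of some fixed length.

Let $Y$ be the part of $\Lambda$ between heights $-M$ and $M$, with $m$ edges deleted below height zero and $m$ deleted above. Take $M$ large, and choose the heights of the deleted edges far from each other and from $0$ and $\pm M$. Then $Y$ is connected. Chain together copies $Y_0,Y_1,\dots$ of $Y$ as follows.

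- Join the $m$ up-slots freed by the lower deletions in $Y_n$ to the $m$ down-slots at the bottom of $Y_{n+1}$.
- Join the $m$ down-slots freed by the upper deletions in $Y_n$ to the $m$ up-slots at the top of $Y_{n+1}$.

Let $K_n$ be the fundamental group of $Y_0\cup\dots\cup Y_n$, and let $K=\bigcup K_n$.

To see that $K_n$ is free, remove the vertices of $Y_0$, working from heights $\pm M$ towards zero, then those of $Y_1$, and so on. When a vertex is reached, its remaining edges all use up-slots or all use down-slots. Their groups form a free factor system of $V'$, so removing the vertex only splits off a free group. Thus $K$ is locally free.

Now join the bottom slots of $Y_0$ to its top slots, enlarging $K_n$ to a subgroup $\hat K_n$ of $G$. The only unused slots now come from deleted edges. Consider a lift to $T$ of one of the copies of $Y$. The wall of a deleted edge is more than $R$ from every other wall bounding this lift, because any such wall is a $G'$-translate of it or has a very different height. It is therefore also more than $R$ from all walls beyond those. By Proposition 6, a vertex group at height zero in $Y_n$ lies in a factor of $\hat K_n$.

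Suppose that $K$ is free. Then $K_0$ lies in a finitely generated free factor $F$ of $K$, and $F\le K_n$ for some $n$. Write $K_{n+1}=F*F'$. The group $\hat K_{n+1}$ is obtained from $K_{n+1}$ by HNN extensions over subgroups of $K_0$. Hence $\hat K_{n+1}=\hat F*F'$ with $\hat F\le\hat K_n$, and every factor of $\hat K_{n+1}$ is conjugate into $\hat K_n$.

So a vertex group of $Y_{n+1}$ is conjugate into $\hat K_n$, and therefore fixes an edge of $T$. This is impossible, as edge stabilizers have infinite index in vertex stabilizers. Thus $K$ is not free, contrary to $G\in\mathcal K$. ∎

Kielak and Linton [19] proved that a virtually compact special hyperbolic group of cohomological dimension at most two with $b_2^{(2)}=0$ is virtually free-by-cyclic. To use this we need two further results.

The first is Jaikin-Zapirain's theorem [15]. Write $\mathcal U$ for the algebra of operators affiliated to an ambient group. If $V_0$ is a subgroup of a finitely generated free group $V$, and no subgroup between them has smaller rank than $V_0$, then $H_1(V_0;\mathcal U)\to H_1(V;\mathcal U)$ is injective.

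The second is Weidmann's theorem [28]. If a finitely generated one-ended group acts minimally and $k$-acylindrically on a tree, the quotient has at most $1+2k(\mathrm{rank}-1)$ vertices. Splittings of torsion-free hyperbolic groups over quasiconvex subgroups are acylindrical [11].

**Proposition 9.** *If $G\in\mathcal K$ is a finite graph of finitely generated free groups with quasiconvex edge groups, then $G\in\mathcal F$.*

**Proof.** By [19] and Proposition 8, it suffices to show that $H_2(G;\mathcal U)=0$, where $\mathcal U=\mathcal U(G)$. Suppose not.

By Marshall Hall's theorem and separability, we may pass to finite index so that each edge group is a free factor of both adjacent vertex groups. Then every subtree of the graph has free fundamental group. Next pass to a finite cover of the graph with large girth $\gamma$. Choose $C$, independent of $\gamma$, that bounds the ranks of the vertex and edge groups. By Weidmann's theorem we may also require that the quotient graph of any finitely generated one-ended subgroup has at most $C$ times its rank edges.

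Let $\Lambda$ be a minimal connected subgraph whose group $P$ has $H_2(P;\mathcal U)\ne0$, and let $n$ be its number of edges. It is not a tree, so $n\ge\gamma$. The group of every proper connected subgraph lies in $\mathcal F$, by [19] and Proposition 8.

Delete an edge on a cycle of $\Lambda$. The resulting group lies in $\mathcal F$ and has rank at most $2Cn+n$. The quotient graph of each surface factor has an image in $\Lambda$ that is not a tree, so the factor has rank at least $\gamma/C$. There are thus $O(n/\gamma)$ conjugacy classes of surface factors. For each in turn, if its image is still intact, delete an edge on a cycle of that image. After $k=O(n/\gamma)$ deletions in all, the graph is connected and its group $V$ has no surface subgroup. So $V$ is free.

Now $P$ is an HNN extension of $V$, with stable letters $t_1,\dots,t_k$ and associated subgroups $E_i$ and $t_iE_it_i^{-1}$. Let $V_0\le V$ have least rank among the subgroups containing all of these, so that its rank is at most $2Ck$. By Jaikin-Zapirain's theorem, the two Mayer–Vietoris maps
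$$\bigoplus_i H_1(E_i;\mathcal U)\to H_1(V_0;\mathcal U),\qquad \bigoplus_i H_1(E_i;\mathcal U)\to H_1(V;\mathcal U)$$
have the same kernel, namely $H_2(P;\mathcal U)$. So the corresponding HNN extension of $V_0$ maps onto $H_2(P;\mathcal U)$. The same is true of its image $Q=\langle V_0,t_1,\dots,t_k\rangle$.

Some factor of $Q$ therefore has non-zero image in $H_2(P;\mathcal U)$. This factor has rank $O(k)$, so its quotient graph has $O(n/\gamma)$ edges. For large $\gamma$ it is conjugate into the group of a proper subgraph of $\Lambda$, whose second homology vanishes. This is a contradiction. ∎

**Proof of the Theorem.** It remains to show that if $G\in\mathcal K$ is the fundamental group of a compact special cube complex, then $G\in\mathcal F$. We induct on the number of edges. Cutting along a hyperplane splits $G$ over a quasiconvex subgroup, and the vertex groups lie in $\mathcal F$ by induction.

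Suppose that $G\notin\mathcal F$. Choose a non-trivial element from each of the finitely many conjugacy classes of surface factors of the vertex groups. Proposition 7 gives a rigid quasiconvex subgroup $H$ containing no conjugate of a non-trivial power of these elements. The vertex groups of the induced splitting of $H$ lie in $\mathcal F$ and contain no surface group, so they are free. By Proposition 9, $H\in\mathcal F$. But no group in $\mathcal F$ is rigid. ∎

Leary, Niblo and Wise [20] built their hyperbolic examples from carefully chosen small cancellation presentations. No such choice is needed.

**Proposition 10.** *Every word-hyperbolic group $F_n\rtimes\mathbb Z$ with $n\geq2$ contains a non-free, locally free subgroup. So does every one-ended finitely presented $C'(1/6)$ group that is not virtually a surface group.*

**Proof.** These groups act geometrically on CAT(0) cube complexes [12, 33]. They are one-ended and are not virtually surface groups, so the Theorem applies. ∎
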